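\documentclass[oneside]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\title[Compactness for the chromatic number at $\beth_\omega$]{On compactness for the chromatic number at $\beth_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 03E35, 05C63; Secondary 03E55, 03E02, 05C15}
\keywords{Chromatic Number, Compactness, Shift Graph, Supercompact Cardinal, Erd\H{o}s Cardinal, Hedetniemi's Conjecture}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathrm C}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
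\newcommand{\res}{{\upharpoonright}}

\newtheorem{fact}{Fact}
\newtheorem{lemma}[fact]{Lemma}
\newtheorem{theorem}[fact]{Theorem}
\newtheorem{corollary}[fact]{Corollary}
\newtheorem{observation}[fact]{Observation}
\newtheorem{proposition}[fact]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[fact]{Definition}
\newtheorem{question}[fact]{Question}

\begin{document}

\begin{abstract}
Erd\H{o}s and Hajnal showed that for every $n<\omega$, there are graphs of arbitrarily large chromatic number whose subgraphs of size at most $\beth_n$ are countably chromatic. We show that this cannot be extended to $\beth_\omega$ in $\ZFC$: relative to infinitely many supercompact cardinals, it is consistent that every graph of chromatic number above $\beth_{\omega+2}$ has an uncountably chromatic subgraph of size less than $\beth_\omega$. A global version yields the infinite weak Hedetniemi conjecture, with an explicit bound, in a model without inaccessible cardinals. We also characterize the least $\omega$-Erd\H{o}s cardinal by the chromatic numbers of explicit graphs, and deduce that if this cardinal exists, then $\beth_{\omega+2}$ cannot be replaced by $\aleph_0$.
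\end{abstract}

\maketitle

\section{Introduction}

For a cardinal $\sigma$, a \emph{$\sigma$-colouring} of a graph $\cG$ is a map from its vertices to $\sigma$ that takes different values on adjacent vertices. The \emph{chromatic number} $\chi(\cG)$ is the least $\sigma$ for which $\cG$ is $\sigma$-colourable. If $\sigma$ is finite, then by a theorem of De Bruijn and Erd\H{o}s~\cite{bruijnerdos}, the $\sigma$-colourability of a graph is decided by its finite subgraphs. We will be concerned with the question of how large the subgraphs have to be when $\sigma$ is infinite. We write $\beth_\alpha(\sigma)$ for the $\alpha$-th iterate of the power function applied to~$\sigma$, with suprema taken at limits, so that $\beth_0(\sigma)=\sigma$ and $\beth_\alpha=\beth_\alpha(\omega)$.

\begin{definition}\label{def:C}
Let $\mu$ and $\sigma\le\tau$ be infinite cardinals. $\CC(\mu,\sigma,\tau)$ is the statement that a graph, of any size, is $\tau$-colourable provided that all of its subgraphs of size less than $\mu$ are $\sigma$-colourable.
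\end{definition}

We refer to the case $\sigma=\tau$ as \emph{exact} compactness. It holds whenever $\mu>\sigma$ is strongly compact, and for $\sigma=\omega$, it is enough that $\mu$ be $\omega_1$-strongly compact~\cite{bm}. On the other hand, Rinot~\cite{rinotgaps} has shown that if $\lambda$ is uncountable, $\square_\lambda$ holds and $2^\lambda=\lambda^+$, then there is a graph of size $\lambda^+$ and chromatic number $\lambda$ whose smaller subgraphs are $\omega$-colourable. Thus every instance of $\CC(\mu,\sigma,\tau)$ fails in $L$, and large cardinals are needed to obtain any of them.

The classical obstruction in $\ZFC$ comes from the \emph{shift graphs}. The vertices of $\Sh_k(\lambda)$ are the increasing $k$-tuples from $\lambda$, and $(\alpha_0,\dots,\alpha_{k-1})$ is adjacent to $(\alpha_1,\dots,\alpha_k)$ whenever $\alpha_0<\dots<\alpha_k<\lambda$.

\begin{theorem}[Erd\H{o}s, Hajnal \cite{eh}]\label{th:eh}
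Let $2\le k<\omega$, and let $\sigma$ be infinite. Every subgraph of $\Sh_k(\lambda)$ of size at most $\beth_{k-1}(\sigma)$ is $\sigma$-colourable, while the chromatic numbers of the graphs $\Sh_k(\lambda)$ are unbounded as $\lambda$ increases.
\end{theorem}

So if $\mu<\beth_\omega$, then $\CC(\mu,\omega,\tau)$ fails for every $\tau$. This leaves the problem of whether $\ZFC$ also refutes $\CC(\beth_\omega,\omega,\tau)$, either for every $\tau$ or at least for $\tau=\omega$. The difficulty at the limit was noticed by Erd\H{o}s and Hajnal, who asked for an uncountably chromatic graph of size $\aleph_{\omega+1}$ with countably chromatic smaller subgraphs.

The positive results at accessible cardinals that we are aware of all bound the size of the graph. Foreman and Laver~\cite{fl} obtained, from a huge cardinal, a model in which every graph of size and chromatic number $\aleph_2$ has a subgraph of size and chromatic number $\aleph_1$. Shelah~\cite[Theorem 5.2]{shelah} obtained, from a supercompact cardinal, a model of the $\GCH$ in which $\CC(\aleph_\omega,\aleph_n,\aleph_n)$ holds for graphs of size $\aleph_{\omega+1}$, for all $0<n<\omega$. See~\cite{lhr} for more on this subject.

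\medskip

Our main result shows that consistently, Theorem~\ref{th:eh} is best possible, with no restriction on the size of the graph.

\begin{theorem}\label{th:main}
If the existence of infinitely many supercompact cardinals is consistent, then so is the following statement. For every graph $\cG$ with $\chi(\cG)>\beth_{\omega+2}$, there is $k<\omega$ such that for every infinite $\sigma<\beth_\omega$, some subgraph of $\cG$ of size less than $\beth_k(\sigma)$ is not $\sigma$-colourable.

In particular, $\CC(\beth_\omega,\omega,\beth_{\omega+2})$ is consistent.
\end{theorem}

Granting the large cardinals, it is therefore independent of $\ZFC$ whether there are graphs of arbitrarily large chromatic number whose subgraphs of size less than $\beth_\omega$ are countably chromatic. The shift graphs show that $k$ has to depend on $\cG$. The same conclusion can be arranged above every cardinal simultaneously:

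\begin{theorem}\label{th:global}
If the existence of a proper class of supercompact cardinals is consistent, then it is consistent that there is no strongly inaccessible cardinal and that $\CC(\beth_\omega(\sigma),\sigma,\beth_{\omega+2}(\sigma))$ holds for every infinite cardinal $\sigma$.
\end{theorem}

This has consequences for the chromatic number of products. Hajnal~\cite{hajnal} showed that Hedetniemi's equation $\chi(\cG\times\cH)=\min\{\chi(\cG),\chi(\cH)\}$ fails for infinite graphs. Its weak form asserts that for every infinite $\sigma$, the product of two graphs of sufficiently large chromatic number is not $\sigma$-colourable. This follows from the existence of a proper class of strongly compact cardinals, and Rinot~\cite{rinothed} refuted it in $L$. We will see in Corollary~\ref{cor:hedetniemi} that it holds in the model of Theorem~\ref{th:global}, where it suffices for both chromatic numbers to exceed $\beth_{\omega+2}(\sigma)$.

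\medskip

Exact compactness behaves differently. Recall that $\lambda\to(\omega)^{<\omega}_2$ means that for every $F\colon[\lambda]^{<\omega}\to2$, there is an infinite $H\subseteq\lambda$ such that $F$ is constant on $[H]^n$ for each $n<\omega$. The least such $\lambda$, if there is one, is the \emph{$\omega$-Erd\H{o}s cardinal} $\kappa(\omega)$. It is strongly inaccessible (see~\cite[Section 7]{kanamori}).

\begin{theorem}\label{th:erdos}
If $\kappa(\omega)$ exists, then there is an uncountably chromatic graph of size $\kappa(\omega)$ all of whose smaller subgraphs are $\omega$-colourable. In particular, $\CC(\beth_\omega,\omega,\omega)$ fails in this case.
\end{theorem}

We have not been able to remove the large cardinal assumption from the last statement, so the case $\tau=\omega$ of the problem remains open in $\ZFC$ alone.

\medskip

The paper is organized as follows. In Section~\ref{section:partitions}, we bound the chromatic number of graphs whose edges can be split into few classes without short odd cycles. In Section~\ref{section:cohen}, which contains the main argument, we extract such partitions from names for colourings in Cohen extensions. We prove Theorems~\ref{th:main} and~\ref{th:global} in Section~\ref{section:models}, and we turn to products in Section~\ref{section:products}. Section~\ref{section:erdos} contains the proof of Theorem~\ref{th:erdos}; it uses no forcing and can be read on its own. Standard facts about forcing and large cardinals can be found in~\cite{jech} and~\cite{kanamori}.

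\section{Partitions without short odd cycles}\label{section:partitions}

\begin{definition}
Let $\kappa$ be an infinite cardinal, and let $1\le k<\omega$. A \emph{$(\kappa,k)$-partition} of a graph is a partition of its set of edges into at most $\kappa$ classes, none of which contains an odd cycle of length at most $k$.
\end{definition}

\begin{lemma}\label{lem:refine}
If $\cG$ has a $(\mu,k)$-partition for every $k\ge1$, then $\chi(\cG)\le2^{2^\mu}$.
\end{lemma}
\begin{proof}
Pick such a partition for every $k$. Their common refinement has at most $\mu^\omega\le2^\mu$ classes. A class $D$ of the refinement contains no odd cycle, so there is a map $c_D$ from the vertices of $\cG$ to $2$ that separates the endpoints of every edge in~$D$. The map $v\mapsto(c_D(v))_D$ then separates the endpoints of every edge of $\cG$.
\end{proof}

Our classes will avoid short odd cycles for the same reason that shift graphs do.

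\begin{lemma}\label{lem:shift}
Let $D$ be a set of oriented edges. Suppose that for every vertex $v$ incident with $D$, we are given an injective function $f_v$ with domain $\{0,\dots,k\}$, and that $f_v(r)=f_u(r+1)$ whenever $(u,v)\in D$ and $r<k$. Then the undirected graph underlying $D$ has no odd cycle of length at most $k$.
\end{lemma}
\begin{proof}
Traverse a cycle of length $\ell\le k$, starting and ending at a vertex $w$. Say that $a$ of the steps follow the orientation and $b=\ell-a$ go against it. We keep track of the position of the value $f_w(a)$ in the functions $f_v$ along the way. A step of the first kind lowers this position by one, and a step of the second kind raises it by one, so it always stays within $\{0,\dots,\ell\}$. At the end, it equals $b$. Hence $f_w(a)=f_w(b)$, which means that $a=b$, and that $\ell$ is even.
\end{proof}

\section{Colourings in Cohen extensions}\label{section:cohen}

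We will use the following two classical results (see~\cite[Chapters 9 and 15]{jech}).

\begin{fact}[Erd\H{o}s, Rado]\label{fact:er}
If $\sigma$ is infinite, $1\le k<\omega$ and $\nu=\beth_{k-1}(\sigma)^+$, then every $d\colon[\nu]^k\to\sigma$ has a homogeneous set of size $\sigma^+$.
\end{fact}

\begin{fact}[Easton]\label{fact:easton}
Let $\theta$ be regular and uncountable, let $\RR$ be $\theta$-cc, and let $\mathbb S$ be ${<}\theta$-closed. Then every sequence of ordinals of length less than $\theta$ in an extension by $\RR\times\mathbb S$ already lies in the corresponding extension by $\RR$.
\end{fact}

Throughout this section, $W$ is a model of $\ZFC$ in which $\theta$ is strongly inaccessible, $\kappa>\theta$ is strongly compact, and $\RR$ is a $\theta$-cc notion of forcing whose underlying set is contained in $\theta$. For $X\in W$, we let $\QQ(X)$ be the set of those partial functions from $X$ to $2$ that belong to $W$ and have size less than $\theta$ there, ordered by reverse inclusion.\footnote{Thus $\QQ(X)$ is always computed in $W$, even when we force with it over a larger model.} If $e\colon X\to Y$ is an injection in $W$ and $p\in\QQ(X)$, we write $e_*p$ for the condition $p\circ e^{-1}\in\QQ(Y)$. Finally, we let $g\times h$ be $\RR\times\QQ(\kappa)$-generic over $W$, and we set $W'=W[g\times h]$.

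\begin{observation}\label{obs:basic}
Let $X\in W$.
\begin{enumerate}
\item In $W'$, $\theta$ is regular, all larger cardinals of $W$ are cardinals, and $2^\theta=\kappa$.
\item In $W'$, $\QQ(X)$ is $\theta^+$-cc, and every set of ordinals of size at most $\theta$ is contained in a set in $W$ of size at most $\theta$.
\item Forcing with $\QQ(X)$ over $W'$ adds no sequence of ordinals of length less than~$\theta$.
\end{enumerate}
\end{observation}
\begin{proof}
In $W$, the forcing $\QQ(\kappa)\times\QQ(X)$ is ${<}\theta$-closed and $\theta^+$-cc. Since $\RR$ has size at most $\theta$, also $\RR\times\QQ(\kappa)\times\QQ(X)$ is $\theta^+$-cc. This yields~(2), and Fact~\ref{fact:easton} yields~(3). Item~(1) follows from the same two properties and a count of nice names.
\end{proof}

The next lemma is an instance of a standard lifting argument, of the kind used by Dow, Tall and Weiss~\cite{dtw} to prove reflection theorems in topology.

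\begin{lemma}\label{lem:generic}
In $W'$, let $\sigma<\kappa$, and let $\cG$ be a graph whose subgraphs of size less than $\kappa$ are $\sigma$-colourable. Then there is a set of ordinals $X\in W$ such that $\QQ(X)$ forces over $W'$ that $\cG$ is $\sigma$-colourable.
\end{lemma}
\begin{proof}
We may assume that the vertex set of $\cG$ is a cardinal $\lambda\ge\kappa$. In $W$, let $j\colon W\to M$ be the ultrapower by a fine, $\kappa$-complete ultrafilter on $[\lambda]^{<\kappa}$. Then $j$ has critical point $\kappa$, the model $M$ is closed under $\theta$-sequences in $W$, and there is $s\in M$ with $j[\lambda]\subseteq s\subseteq j(\lambda)$ and $|s|^M<j(\kappa)$. Let $X=j(\kappa)\setminus\kappa$, so that
\[j(\RR\times\QQ(\kappa))=\RR\times\QQ(j(\kappa))\cong\RR\times\QQ(\kappa)\times\QQ(X).\]
Let $h'$ be any $\QQ(X)$-generic filter over $W'$. As $j$ fixes all conditions of $\RR\times\QQ(\kappa)$, it lifts to an elementary embedding $j\colon W'\to M[g\times h\times h']$ that is definable in $W'[h']$. By elementarity, and since $j(\sigma)=\sigma$, the subgraph of $j(\cG)$ induced on $s$ has a $\sigma$-colouring $c$. Then $v\mapsto c(j(v))$ is a $\sigma$-colouring of $\cG$ in $W'[h']$.
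\end{proof}

One would usually go on to show that the forcing cannot have added such a colouring. This is false here, for $\QQ(X)$ increases $2^\theta$, and can thereby lower the chromatic numbers of shift graphs. However, if $\theta$ lies many exponentials above $\sigma$, then only shifts of long tuples can become $\sigma$-colourable in this way. We will show that something similar is true of arbitrary graphs. To this end, we sort the edges according to how the supports of two names overlap, and examine the orbits of the resulting partial maps. An orbit analysis of this sort was used by Halevi, Kaplan and Shelah~\cite{hks} for graphs that are definable on tuples of indiscernibles.

\begin{proposition}\label{prop:partition}
In $W'$, let $1\le k<\omega$, and let $\sigma$ be an infinite cardinal with $\beth_{k-1}(\sigma)^+<\theta$. If all subgraphs of $\cG$ of size less than $\kappa$ are $\sigma$-colourable, then $\cG$ has a $(\kappa,k)$-partition.
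\end{proposition}
\begin{proof}
We work in $W'$. Let $X$ be given by Lemma~\ref{lem:generic}, and let $\dot c$ be a $\QQ(X)$-name that is forced to be a $\sigma$-colouring of $\cG$. For every vertex $v$, pick a maximal antichain of conditions that decide $\dot c(v)$. By Observation~\ref{obs:basic}(2), the domains of these conditions are all contained in a single set $a_v\subseteq X$ of size at most $\theta$ with $a_v\in W$. Let $e_v\colon\gamma_v\to a_v$ be the increasing enumeration of $a_v$. Then $e_v\in W$ and $\gamma_v<\theta^+$. Let
\[T_v=\{(p,\xi)\in\QQ(\gamma_v)\times\sigma\mid (e_v)_*p\Vdash\dot c(v)=\xi\}.\]
By the choice of $a_v$, the conditions that occur in $T_v$ are dense in $\QQ(\gamma_v)$. We call $(\gamma_v,T_v)$ the \emph{type} of $v$. Since $\QQ(\gamma_v)$ has size at most $\theta$, there are at most $2^\theta=\kappa$ types.

Fix an orientation of the edges of $\cG$. If the endpoints of an edge have different types, we label it by the unordered pair of these types. The edges that carry a given label of this kind form a bipartite graph. If both endpoints of an edge $(u,v)$ have type $(\gamma,T)$, we label it by $(\gamma,T,\rho)$, where $\rho$ is the partial map from $\gamma$ to $\gamma$ given by
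\[\rho(i)=i'\iff e_v(i)=e_u(i').\]
Note that $\rho$ is strictly increasing and belongs to $W$. There are at most $\kappa$ labels, so it remains to show that the set $D$ of all edges with a given label $(\gamma,T,\rho)$ contains no odd cycle of length at most $k$. We may assume that $D$ is nonempty.

Let $(u,v)\in D$. If $(p,\xi)$ and $(q,\xi)$ both belong to $T$, then $(e_u)_*p$ and $(e_v)_*q$ are incompatible, for a common extension would force that $\dot c(u)=\dot c(v)$. In terms of $\rho$, this says:
\begin{equation}\label{eq:conflict}
\text{if $(p,\xi),(q,\xi)\in T$, then for some $i$, $q(i)$ and $p(\rho(i))$ are defined and differ.}
\end{equation}

\begin{claim}
There is $i<\gamma$ such that $i,\rho(i),\dots,\rho^k(i)$ are defined and pairwise distinct.
\end{claim}
\begin{proof}
Suppose not. Let $Z$ be the set of fixed points of $\rho$, and let $B=\gamma\setminus\ran\,\rho$. Since $\rho$ is strictly increasing, the iterates of a point outside of $Z$ under $\rho$, or under $\rho^{-1}$, form a strictly monotone sequence for as long as they are defined. By our assumption, $\rho^{-1}$ can be applied to such a point fewer than $k$ times. Every element of $\gamma\setminus Z$ can therefore be written uniquely as $\rho^r(b)$ with $b\in B$, and $r<k$ in this representation.

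Let $\nu=\beth_{k-1}(\sigma)^+$, as computed in $W'$, and let $Y\in W$ be the disjoint union of $Z$ and $B\times\nu$. For every increasing tuple $\vec\alpha=(\alpha_0,\dots,\alpha_{k-1})$ from $\nu$, define an injection $e_{\vec\alpha}\colon\gamma\to Y$ by
\[e_{\vec\alpha}(i)=i\ \text{ for }i\in Z,\qquad e_{\vec\alpha}(\rho^r(b))=(b,\alpha_r)\ \text{ for }b\in B.\]
These maps belong to $W$. If $\alpha_0<\dots<\alpha_k<\nu$, and we let $\vec\alpha=(\alpha_0,\dots,\alpha_{k-1})$ and $\vec\beta=(\alpha_1,\dots,\alpha_k)$, then
\begin{equation}\label{eq:overlap}
e_{\vec\beta}(i)=e_{\vec\alpha}(\rho(i))\quad\text{for every }i\in\dom\,\rho.
\end{equation}
Indeed, both sides equal $i$ if $i\in Z$, and both equal $(b,\alpha_{r+1})$ if $i=\rho^r(b)$.

Let $K$ be $\QQ(Y)$-generic over $W'$. For every $\vec\alpha$, the conditions $(e_{\vec\alpha})_*p$, for $p$ occurring in $T$, form a predense subset of $\QQ(Y)$. We may thus let $d(\vec\alpha)$ be the least $\xi<\sigma$ for which there is $p$ with $(p,\xi)\in T$ and $(e_{\vec\alpha})_*p\in K$. Since $\nu<\theta$, Observation~\ref{obs:basic}(3) shows that $d\colon[\nu]^k\to\sigma$ belongs to $W'$. Applying Fact~\ref{fact:er} in $W'$, we find $\vec\alpha$ and $\vec\beta$ as above with $d(\vec\alpha)=d(\vec\beta)=\xi$, say. There are then $(p,\xi),(q,\xi)\in T$ such that both $(e_{\vec\alpha})_*p$ and $(e_{\vec\beta})_*q$ belong to $K$. But these two conditions are incompatible by~\eqref{eq:conflict} and~\eqref{eq:overlap}.
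\end{proof}

Fix $i$ as in the claim. For every vertex $v$ of type $(\gamma,T)$ and every $r\le k$, let $f_v(r)=e_v(\rho^r(i))$. Each $f_v$ is injective, and whenever $(u,v)\in D$ and $r<k$, the definition of $\rho$ gives $f_v(r)=f_u(r+1)$. By Lemma~\ref{lem:shift}, $D$ contains no odd cycle of length at most $k$.
\end{proof}

\section{Constructing the models}\label{section:models}

We now arrange for Proposition~\ref{prop:partition} to be applicable at each step of the beth function, and we treat Theorems~\ref{th:main} and~\ref{th:global} together. A supercompact cardinal $\kappa$ is \emph{indestructible} if it remains supercompact after any ${<}\kappa$-directed closed set forcing. Laver~\cite{laver} showed how to make one supercompact cardinal indestructible, and by a theorem of Apter~\cite{apter}, there is a forcing extension in which all supercompact cardinals of the ground model are indestructibly supercompact.

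Let $\eta=\omega$ in the case of Theorem~\ref{th:main}, and let $\eta=\Ord$ in the case of Theorem~\ref{th:global}. In the latter case, we may first pass to a rank-initial segment of the universe, if necessary, so that no regular cardinal is a limit of supercompact cardinals. In both cases, we may therefore assume that $I$ is a class of indestructibly supercompact cardinals that has order type $\eta$ and has no regular limit point. For $\alpha<\eta$, we define $\kappa_\alpha$ as follows:
\begin{itemize}
\item $\kappa_0=\omega$,
\item $\kappa_{\alpha+1}$ is the least element of $I$ above $\kappa_\alpha$, and
\item $\kappa_\alpha=(\sup_{\beta<\alpha}\kappa_\beta)^+$ if $\alpha$ is a limit ordinal.
\end{itemize}
By Solovay's theorem (see~\cite[Chapter 20]{jech}), $2^\mu=\mu^+$ for every singular strong limit cardinal $\mu$ above a supercompact cardinal. Hence $\kappa_\alpha^{<\kappa_\alpha}=\kappa_\alpha$ for all $\alpha<\eta$.

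Let $\Add(\kappa_\alpha,\kappa_{\alpha+1})$ consist of the partial functions from $\kappa_{\alpha+1}$ to $2$ of size less than~$\kappa_\alpha$. Let $\PP$ be the product of these forcings for $\alpha<\eta$, with arbitrary sets as supports.\footnote{If $\eta=\Ord$, this is an Easton product, because $I$ has no regular limit point. It preserves $\ZFC$ by the usual argument \cite[Chapter 15]{jech}, based on the factorization in the proof of Lemma~\ref{lem:arithmetic}.} Let $G$ be $\PP$-generic over $V$. We write $\PP_{<\beta}$, $\PP_{[\alpha,\beta)}$, $G_{<\beta}$ and $G_{[\alpha,\beta)}$ for the restrictions to the indicated sets of coordinates.

\begin{lemma}\label{lem:arithmetic}
Let $\alpha<\eta$.
\begin{enumerate}
\item $\PP_{<\alpha+1}$ has size $\kappa_{\alpha+1}$ and is $\kappa_\alpha^+$-cc.
\item Every sequence of ordinals of length less than $\kappa_{\alpha+1}$ in $V[G]$ belongs to $V[G_{<\alpha+1}]$.
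\item $\PP$ preserves all cardinals up to $\kappa_{\alpha+1}$, and $2^{\kappa_\alpha}=\kappa_{\alpha+1}$ in $V[G]$.
\end{enumerate}
\end{lemma}
\begin{proof}
$\PP_{<\alpha}$ has size at most $\kappa_\alpha$, while $\Add(\kappa_\alpha,\kappa_{\alpha+1})$ has size $\kappa_{\alpha+1}$ and is $\kappa_\alpha^+$-cc. This gives~(1). The product of the remaining factors is ${<}\kappa_{\alpha+1}$-closed, so~(2) follows from Fact~\ref{fact:easton}. By~(1) and~(2), the cardinals in the interval $(\kappa_\alpha,\kappa_{\alpha+1}]$ are preserved, and $\kappa_\alpha$ has exactly $\kappa_{\alpha+1}$ subsets in $V[G]$. The limit points of $I$ are then preserved as well. Finally, if $\kappa_\alpha$ were collapsed for a limit ordinal $\alpha$, its new cofinality would be less than $\kappa_\beta$ for some $\beta<\alpha$, as its predecessor is singular. By~(2), this would be witnessed in $V[G_{<\beta+1}]$, contradicting~(1).
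\end{proof}

\begin{lemma}\label{lem:model}
In $V[G]$, let $\sigma$ be an infinite cardinal, with $\sigma<\beth_\omega$ in case $\eta=\omega$, and let $1\le k<\omega$. If all subgraphs of $\cG$ of size less than $\beth_{k+2}(\sigma)$ are $\sigma$-colourable, then $\cG$ has a $(\beth_{k+2}(\sigma),k)$-partition.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:arithmetic}, $\beth_n=\kappa_n$ for all $n<\omega$ in $V[G]$. In either case, there is thus a least $\alpha<\eta$ with $\sigma\le\kappa_\alpha$. We have $\kappa_\alpha\le2^\sigma$: this is clear if $\alpha=0$, it follows from Lemma~\ref{lem:arithmetic}(3) if $\alpha$ is a successor, and $\kappa_\alpha\le\sigma^+$ if $\alpha$ is a limit. Let $\theta=\kappa_{\alpha+k}$ and $\kappa=\kappa_{\alpha+k+1}$. Then in $V[G]$,
\[\beth_{k-1}(\sigma)^+\le\kappa_{\alpha+k-1}^+<\theta\qquad\text{and}\qquad\kappa\le\beth_{k+2}(\sigma).\]

We may assume that the vertex set of $\cG$ is a cardinal $\lambda$. If $\eta=\omega$, let $\beta=\omega$. Otherwise, let $\beta>\alpha+k+1$ be a successor ordinal with $\lambda<\kappa_\beta$. Let $W'=V[G_{<\beta}]$. By Lemma~\ref{lem:arithmetic}(2), $W'$ contains $\cG$, its subgraphs and their $\sigma$-colourings, and it computes $\beth_{k-1}(\sigma)^+$ correctly.

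Let $W=V[G_{[\alpha+k+1,\beta)}]$. This is an extension of $V$ by ${<}\kappa$-directed closed set forcing, so $\kappa$ is supercompact in $W$, and $W$ has the same sequences of ordinals of length less than $\kappa$ as $V$. In particular, in $W$, the cardinal $\theta$ is strongly inaccessible, $\RR=\PP_{<\alpha+k}$ is $\theta$-cc and of size $\theta$, and $\QQ(\kappa)$ is the factor of $\PP$ at coordinate $\alpha+k$. As $W'$ is an extension of $W$ by $\RR\times\QQ(\kappa)$, we are in the situation of Section~\ref{section:cohen}. By Proposition~\ref{prop:partition}, $\cG$ has a $(\kappa,k)$-partition in $W'$, and hence in $V[G]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\eta=\omega$, work in $V[G]$, and assume that $\chi(\cG)>\beth_{\omega+2}$. By Lemma~\ref{lem:refine}, there is $k\ge1$ such that $\cG$ has no $(\beth_\omega,k)$-partition. If $\sigma<\beth_\omega$ is infinite, then $\beth_{k+2}(\sigma)<\beth_\omega$. So by Lemma~\ref{lem:model}, some subgraph of $\cG$ of size less than $\beth_{k+2}(\sigma)$ is not $\sigma$-colourable, and $k+2$ is as required.
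\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:global}]
Let $\eta=\Ord$, and work in $V[G]$. If all subgraphs of $\cG$ of size less than $\beth_\omega(\sigma)$ are $\sigma$-colourable, then by Lemma~\ref{lem:model}, $\cG$ has a $(\beth_\omega(\sigma),k)$-partition for every $k\ge1$. Lemma~\ref{lem:refine} then yields that $\chi(\cG)\le\beth_{\omega+2}(\sigma)$.

By Lemma~\ref{lem:arithmetic}(3), no interval $(\kappa_\alpha,\kappa_{\alpha+1}]$ contains a strong limit cardinal, and $\kappa_\alpha$ is a successor cardinal for limit $\alpha$. Every uncountable strong limit cardinal is therefore a limit point of $I$, and is thus singular.
\end{proof}

\section{Products of graphs}\label{section:products}

The vertices of the product $\cG\times\cH$ are the pairs $(u,x)$, for vertices $u$ of $\cG$ and $x$ of~$\cH$. Two pairs are adjacent if they are adjacent in both coordinates. The link between products and small subgraphs is the following argument of Hajnal~\cite{hajnal}.

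\begin{lemma}\label{lem:hajnal}
Let $\mu$ be a strong limit cardinal, and let $\sigma<\mu$ be infinite. If $\chi(\cH)\ge\mu$ and $\cG\times\cH$ is $\sigma$-colourable, then all subgraphs of $\cG$ of size less than $\mu$ are $\sigma$-colourable.
\end{lemma}
\begin{proof}
Let $c$ be a $\sigma$-colouring of $\cG\times\cH$, and let $A$ be a set of fewer than $\mu$ vertices of $\cG$. As $\sigma^{|A|}<\chi(\cH)$, there are adjacent vertices $x$ and $y$ of $\cH$ such that $c(u,x)=c(u,y)$ for all $u\in A$. If $u,v\in A$ are adjacent, then $c(u,x)\ne c(v,y)=c(v,x)$. So $u\mapsto c(u,x)$ is a $\sigma$-colouring of the subgraph induced on $A$.
\end{proof}

\begin{corollary}\label{cor:hedetniemi}
The following statements hold in the model of Theorem~\ref{th:global}.
\begin{enumerate}
\item If $\sigma$ is infinite, $\chi(\cG)>\beth_{\omega+2}(\sigma)$ and $\chi(\cH)\ge\beth_\omega(\sigma)$, then $\chi(\cG\times\cH)>\sigma$.
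\item If $\lambda$ is a limit of uncountable strong limit cardinals, for instance $\lambda=\beth_{\omega^2}$, then $\chi(\cG\times\cH)=\lambda$ whenever $\min\{\chi(\cG),\chi(\cH)\}=\lambda$.
\item For $\lambda$ as in (2), every graph of chromatic number at least $\lambda$ has a subgraph of size and chromatic number $\lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
Item~(1) follows from Lemma~\ref{lem:hajnal} and $\CC(\beth_\omega(\sigma),\sigma,\beth_{\omega+2}(\sigma))$. If $\lambda$ is as in~(2), then $\beth_{\omega+2}(\sigma)<\lambda$ for every infinite $\sigma<\lambda$. So~(2) follows from~(1), together with the fact that a colouring of either factor induces one of the product. For~(3), pick a subgraph of size less than $\lambda$ that is not $\sigma$-colourable for every infinite $\sigma<\lambda$, and take the union of these subgraphs.
\end{proof}

\section{Erd\H{o}s cardinals and exact compactness}\label{section:erdos}

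In this section, we prove Theorem~\ref{th:erdos}. We first show that ordinary $\omega$-colourings can simulate colourings in which each colour has its own edge relation. If $E$ is a binary relation, we call a set $A$ \emph{$E$-independent} if there are no $s,t\in A$, distinct or not, with $s\mathrel Et$.

\begin{definition}\label{def:gadget}
Let $\vec E=\langle E_m\mid m<\omega\rangle$ be a $\subseteq$-decreasing sequence of symmetric relations on a set $S$. The graph $\cG(\vec E)$ has vertex set $S\times{}^\omega\omega$. Two vertices $(s,x)$ and $(t,y)$ are adjacent if there is $m<\omega$ such that
\begin{itemize}
\item $s\mathrel{E_m}t$, and
\item $x(n)\ne y(n)$ for all $n\ge m$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:gadget}
$\cG(\vec E)$ is $\omega$-colourable if and only if $S$ is a countable union of sets each of which is $E_m$-independent for some $m$. In this case, we can write $S=\bigcup_{k<\omega}A_k$ so that each $A_k$ is $E_k$-independent.
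\end{lemma}
\begin{proof}
Assume first that $S=\bigcup_{k<\omega}A_k$, where $A_k$ is $E_{m_k}$-independent. Give $(s,x)$ the colour $(k,x(m_k))$, where $k$ is least with $s\in A_k$. If $m$ witnesses that $(s,x)$ and $(t,y)$ are adjacent, and $s,t\in A_k$, then $m<m_k$, because $\vec E$ is decreasing. Hence $x(m_k)\ne y(m_k)$, and we have defined a colouring with countably many colours.

Now let $c$ be an $\omega$-colouring of $\cG(\vec E)$. Let $A_k$ be the set of all $s\in S$ such that
\[\forall y\in{}^\omega\omega\ \exists x\in{}^\omega\omega\ [\,c(s,x)=k\ \land\ \forall n\ge k\ x(n)\ne y(n)\,].\]
Suppose that some $s\in S$ belongs to no $A_k$, and let $y_k$ witness that $s\notin A_k$. Pick $x\in{}^\omega\omega$ with $x(n)\notin\{y_k(n)\mid k\le n\}$ for all $n$. For $k=c(s,x)$, this contradicts the choice of $y_k$. So the sets $A_k$ cover $S$.

Finally, let $s,t\in A_k$. As $t\in A_k$, there is $y$ with $c(t,y)=k$. As $s\in A_k$, there is $x$ with $c(s,x)=k$ and $x(n)\ne y(n)$ for all $n\ge k$. Since $(s,x)$ and $(t,y)$ have the same colour, they are not adjacent, and so $s\mathrel{E_k}t$ fails.
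\end{proof}

For an infinite ordinal $\lambda$, let $S_\lambda$ be the set of strictly increasing functions from $\omega$ to $\lambda$. For $s\in S_\lambda$, define $s^+\in S_\lambda$ by $s^+(i)=s(i+1)$. Let
\[s\mathrel{E_m}t\iff t\res m=s^+\res m\ \text{ or }\ s\res m=t^+\res m,\]
and let $\cE_\lambda$ be the graph $\cG(\vec E)$ for this sequence of relations on $S_\lambda$. The second half of the next proof is the familiar passage from sequences whose type is invariant under the shift, as studied by Silver~\cite{silver}, to indiscernibles.

\begin{proposition}\label{prop:erdos}
$\cE_\lambda$ is uncountably chromatic if and only if $\lambda\to(\omega)^{<\omega}_2$.
\end{proposition}
\begin{proof}
We identify finite subsets of $\lambda$ with their increasing enumerations. Assume that $\lambda\to(\omega)^{<\omega}_2$, and suppose that $\cE_\lambda$ is $\omega$-colourable. By Lemma~\ref{lem:gadget}, $S_\lambda=\bigcup_{k<\omega}A_k$, where $A_k$ is $E_k$-independent. For $a\in[\lambda]^k$, let $F(a)=1$ if $a=t\res k$ for some $t\in A_k$, and let $F(a)=0$ otherwise. Let $s\in S_\lambda$ enumerate a homogeneous set for $F$, and pick $k$ with $s\in A_k$. Then $F(s^+\res k)=F(s\res k)=1$, so there is $t\in A_k$ with $t\res k=s^+\res k$. This means that $s\mathrel{E_k}t$, which is a contradiction.

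\medskip

Now assume that $F\colon[\lambda]^{<\omega}\to2$ has no infinite homogeneous set. Let $\cA$ be the structure with domain $\lambda$, with the ordering of $\lambda$, and with an $n$-ary predicate coding $F\res[\lambda]^n$ for every $n\ge1$. For each formula $\varphi(x_0,\dots,x_{m-1})$, the set
\[A_\varphi=\{s\in S_\lambda\mid\cA\models\varphi(s\res m)\land\lnot\varphi(s^+\res m)\}\]
is $E_m$-independent. By Lemma~\ref{lem:gadget}, it suffices to show that these countably many sets cover $S_\lambda$.

Suppose that $s$ belongs to none of them, so that $s$ and $s^+$ satisfy the same formulas in $\cA$. Let $N$ be the set of elements that are definable in $\cA$ with parameters from $\ran\,s$. As $\cA$ is well-ordered, $N$ is the domain of an elementary substructure, and the map $s(i)\mapsto s(i+1)$ extends to an elementary embedding $j\colon N\to N$. Let $\alpha_0$ be the least element of $N$ that is moved by $j$, and let $\alpha_{n+1}=j(\alpha_n)$. Since $j$ is an order-preserving map of a well-ordered set into itself, the $\alpha_n$ are strictly increasing. As $j$ fixes the elements of $N$ below $\alpha_0$, whenever $p<\omega$ and $i_1<\dots<i_q<\omega$, we have
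\[N\models\forall\xi_1<\dots<\xi_p<\alpha_0\ \ F(\vec\xi,\alpha_{i_1},\dots,\alpha_{i_q})=F(\vec\xi,\alpha_{i_1+1},\dots,\alpha_{i_q+1}).\]
Applying $j^r$, we see that the same holds with $\alpha_r$ in place of $\alpha_0$ whenever $r\le i_1$. Taking $r=i_1$, it follows that the value of $F$ on an increasing tuple of $\alpha_n$'s does not change if we add $1$ to all indices in a final segment of this tuple. Every increasing $n$-tuple of indices arises from $(0,\dots,n-1)$ by finitely many such steps. Hence $\{\alpha_n\mid n<\omega\}$ is homogeneous for $F$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:erdos}]
Let $\kappa=\kappa(\omega)$. Since $\kappa$ is strongly inaccessible, $\cE_\kappa$ has size $\kappa$, and each of its subgraphs of smaller size is a subgraph of $\cE_\lambda$ for some infinite $\lambda<\kappa$. By Proposition~\ref{prop:erdos}, $\cE_\kappa$ is uncountably chromatic, while $\cE_\lambda$ is $\omega$-colourable for all such $\lambda$.
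\end{proof}

If the construction of Section~\ref{section:models} is carried out with $\eta=\omega$ below a measurable cardinal, then this cardinal remains measurable, and so $\kappa(\omega)$ exists in $V[G]$. In that model, $\CC(\beth_\omega,\omega,\beth_{\omega+2})$ holds and $\CC(\beth_\omega,\omega,\omega)$ fails.

\section*{Open Questions}

The bound $\beth_\omega$ on the size of the subgraphs in Theorem~\ref{th:main} is optimal, but we do not know whether the bound $\beth_{\omega+2}$ on the chromatic number is. Moreover, $\beth_n$ is weakly inaccessible in our models for every $0<n<\omega$, and the proof of Proposition~\ref{prop:partition} depends on a chain condition that collapsing forcings do not have.

\begin{question}\leavevmode
\begin{itemize}
\item Does $\ZFC$ refute $\CC(\beth_\omega,\omega,\omega)$?
\item Is $\CC(\beth_\omega,\omega,\beth_\omega)$, or even $\CC(\beth_\omega,\omega,2^{\aleph_0})$, consistent?
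\item Is it consistent with the $\GCH$ that $\CC(\aleph_\omega,\omega,\tau)$ holds for some $\tau$?
\end{itemize}
\end{question}

\end{document}
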